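\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\Pj}{\mathbb P}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\JJ}{\mathcal J}
\newcommand{\Lim}{\operatorname{Lim}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\supp}{\operatorname{supp}}

\title{Normal forms of inverse branches and the dynamical Manin--Mumford problem for hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove Zhang's dynamical Manin--Mumford and Bogomolov conjectures for every endomorphism of $\Pj^k$ over $\Qb$ and every hypersurface containing no totally invariant subvariety. For a Zariski dense open set of maps, this covers all hypersurfaces.

We first show that the forward images of a counterexample would approximate the Green current. The Poincar\'e--Dulac normalization of inverse branches then turns this current into an average of polynomial hypersurfaces. This forces the map to come from an algebraic group, or to preserve a fibration on a finite cover.
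\end{abstract}

\section{Introduction and results}

A hypersurface of $(\C^*)^k$ in which torsion points are Zariski dense is a torsion translate of a subtorus. In dynamical terms, a hypersurface with many preperiodic points for $z\mapsto z^d$ is itself preperiodic. Zhang conjectured that this persists for all polarized dynamical systems \cite{Z1,Z4}. We consider here the hypersurfaces of projective spaces.

Let $f$ be an endomorphism of $\Pj^k$ of degree $d\ge2$, with $k\ge2$. When $f$ is defined over $\Qb$, we write $\hat h$ for its canonical height. A subvariety is \emph{small} if, for every $\epsilon>0$, its points with $\hat h<\epsilon$ are Zariski dense in it. This is the case when its preperiodic points are Zariski dense. An irreducible subvariety $W\ne\Pj^k$, possibly a point, is \emph{totally invariant} if $f^{-N}(W)=W$ for some $N\geq 1$. There are finitely many of them, and there is none when $f$ lies in a suitable Zariski dense open set \cite{DS1,DS4}.

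\begin{thm}\label{main}
Let $f$ be an endomorphism of $\Pj^k$ and $V$ an irreducible hypersurface, both defined over $\Qb$. Assume that $V$ contains no totally invariant subvariety. If $V$ is small, in particular if its preperiodic points are Zariski dense, then $V$ is preperiodic.
\end{thm}

\begin{cor}
Assume that $f$ has no totally invariant subvariety, or that $f$ is a regular polynomial map of $\C^k$ and that the hyperplane at infinity is the only one. Then every small irreducible hypersurface is preperiodic.
\end{cor}

Zhang's statement fails for general polarized systems \cite{GTZ}, but no exception occurs here, even for Latt\`es maps. Besides the cases coming from algebraic groups \cite{Z2,Z3}, it was proved for split maps of $(\Pj^1)^k$ by Ghioca--Nguyen--Ye \cite{GNY}; see \cite{JY} for a uniform version. Dujardin--Favre--Ruggiero \cite{DFR} treated regular polynomial maps of $\C^2$ and curves having a point at infinity which is not eventually superattracting. Fakhruddin \cite{F2} treated very general endomorphisms. Gauthier--Taflin \cite{GT} study sparsity and uniformity in families, and Y.~Zhang \cite{ZY} shows that, for a general map, the hypersurfaces allowed by the amended conjecture are preperiodic. Theorem \ref{main} holds in every dimension and for every map. We do not treat hypersurfaces containing a totally invariant subvariety, higher codimension, or transcendental coefficients.

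The proof has an arithmetic part and an analytic part. Let $T$ be the Green current of $f$ and $\mu=T^k$. Yuan's theorem \cite{Y} describes the measures $T^{k-1}\wedge[V]$ for small $V$. We need to describe the currents $[V]$ themselves. The height $h(Q)$ of a form is recalled in subsection \ref{heights}.

\begin{thm}\label{equi}
Let $f$ and the forms $Q_n$ be defined over a number field $K$. Assume that $h(Q_n)\to0$ and that $\max_y\mult_yQ_n/\deg Q_n\to0$. Then $[Q_n=0]/\deg Q_n\to T$ at every archimedean place.
\end{thm}

We fix a Banach limit $\Lim$ and set $V_n=f^n(V)$, $S_n=[V_n]/\deg V_n$. A counterexample to Theorem \ref{main} will satisfy $\Lim S_n=T$. The second step shows how restrictive this is. Let $Y=\Pj(T^*\Pj^k)$, and let $\tilde\mu$ be the Banach limit of the lifts of $T^{k-1}\wedge S_n$ to $Y$ by the conormal direction of $V_n$.

\begin{thm}\label{rigid}
Let $f$ be an endomorphism of $\Pj^k(\C)$ and $V$ a non-preperiodic irreducible hypersurface such that $\Lim S_n=T$. Then all the Lyapunov exponents of $\mu$ are equal, and an iterate $f^N$ satisfies one of the following.
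\begin{enumerate}
\item[(a)] $f^N\circ\psi=\psi\circ\varphi$ for a dominant morphism $\psi:\mathbb G\to\Pj^k$ with finite fibers. Either $\mathbb G$ is an abelian variety and $\varphi$ is an endomorphism with scalar differential, or $\mathbb G=(\C^*)^k$ and $\varphi$ is the $d^N$-th power map.
\item[(b)] $f^N$ preserves an irreducible variety $Z\subset Y$, generically finite over $\Pj^k$, such that $\tilde\mu(Z)>0$. The tautological hyperplane field on $Z$ is a foliation with a rational first integral.
\end{enumerate}
\end{thm}

The key tool is the normalization of inverse branches of Berteloot--Dupont--Molino \cite{BDM}. Magnified along an inverse branch, a smooth piece of $V_n$ becomes a polynomial hypersurface in the normal coordinates. Since $T$ is invariant under these magnifications, it is itself made of such hypersurfaces.

Several other ideas are borrowed. Inverse branches are used for rigidity in \cite{BDu,CD,DT,Ta}. Dinh \cite{Di} studies limits of varieties through their conormal lifts. We use Ledrappier's invariance principle \cite{L}, a ramification argument of Favre--Pereira \cite{FP}, and Poincar\'e maps as in Dinh--Sibony \cite{DS2}. Two polarizations are compared as in \cite{GNY}. Replacing a form by its derivatives is a standard device of Diophantine approximation, and the argument with product measures in subsection \ref{end} is of Darmois--Skitovich type.

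\section{Generalities}

\subsection{Two lemmas on currents}

Let $F$ be a homogeneous lift of $f$, $G=\lim d^{-n}\log\|F^n\|$, and $J=\supp\mu$. We also write $G$ for local potentials of $T$, and $\omega$ for the Fubini--Study form. Pull-backs by bundle projections are omitted from the notation. The measure $\mu$ is mixing and charges no analytic set. Its exponents $\lambda_1\ge\dots\ge\lambda_k$ are positive, and $J$ has a dense set of repelling periodic points \cite{BD,DS1}. We use two standard facts \cite{De}.

(C1) Closed positive $(1,1)$-currents $R_n\le CT$ have continuous potentials. If they converge weakly, so do their wedge products. Indeed Hartogs' lemma, applied to potentials $v_n$ and to $CG-v_n$, gives uniform convergence.

(C2) If $R$ is closed positive and $\Sigma$ is analytic, then $1_\Sigma R$ is closed. Moreover $1_\Sigma(R\wedge dd^cv)=(1_\Sigma R)\wedge dd^cv$ for $v$ continuous and psh.

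\begin{lem}\label{pos}
Let $B$ be a ball in some holomorphic coordinates, with $\mu(B)>0$. There is an open set $O\subset B$ meeting $J$ such that $T^j\wedge[\Lambda]\ne0$ on $B$ for every $j$-dimensional affine subspace $\Lambda$ meeting $O$.
\end{lem}

\begin{proof}
Let $w\ge G$ be the maximal psh function on $B$ equal to $G$ on $\partial B$, and let $O=\{w>G\}$. If $\mu(O)=0$, the domination principle gives $w=G$, hence $\mu(B)=0$. So $O$ meets $J$. If $\Lambda$ meets $O$ and $j\geq1$, then $G$ is not maximal on $\Lambda\cap B$.
\end{proof}

\begin{lem}\label{transv}
Let $R=\int[A]\,dm(A)$ have continuous potentials on an open set of $\C^k$. Assume that the $A$ are components of the traces of smooth irreducible algebraic hypersurfaces of bounded degree. Then $R^k=\int[A_1\cap\dots\cap A_k]\,dm^{\otimes k}$, and almost all these intersection points are transversal.
\end{lem}

\begin{proof}
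Since the potentials are finite everywhere, $R\wedge[L]=\int[A\cap L]\,dm(A)$ for every analytic set $L$. This gives the formula. Split $m$ into countably many pieces, each carried by an irreducible algebraic family $(P_a)_{a\in\mathcal A}$ and charging no proper subfamily. As $m$ has no atom, the envelope $\{y\in A_a:\partial_aP_a(y)=0\}$ is a proper analytic subset of $A_a$ for generic $a$. It is thus negligible for $[A_a]\wedge R^{k-1}$. Away from the envelopes the incidence variety is smooth, and the non-transversal intersections are the critical points of its projection to $\mathcal A_1\times\dots\times\mathcal A_k$. The critical values lie in a proper subvariety, which is negligible by Fubini's theorem.
\end{proof}

\subsection{Heights}\label{heights}

Let $f$ be defined over $K$. Each place $v$ has a weight $n_v$, a Green function $G_v$, a curvature $T_v$ and a measure $\mu_v=T_v^k$. For a form $Q$ of degree $D$ over $K$, we set
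\[ u_v=\frac1D\log|Q|_v-G_v,\qquad h(Q)=\sum_vn_v\int u_v\,d\mu_v .\]
This is the normalized canonical height of $\{Q=0\}$ \cite{CLT}. It vanishes for small hypersurfaces, by Zhang's inequalities \cite{Z1}. The energy of a $T_v$-psh function $w$ is
\[E_v(w)=\frac1{k+1}\sum_{j=0}^k\int w\,(T_v+dd^cw)^j\wedge T_v^{k-j}.\]

(H1) For continuous $w$, $E_v(w)\le\int w\,d\mu_v$, by the local Hodge index theorem \cite{YZ}. At an archimedean place this holds for all $T$-psh functions, with equality only for constants. There, for the $L^1$ topology, $E_v$ is upper semicontinuous and $w\mapsto\int w\,d\mu$ is continuous \cite{BBGZ,DS1}.

(H2) If forms $Q_i$ of degree $D'$ have no common zero and $w_v=\frac1{D'}\log\max_i|Q_i|_v-G_v$, then $\sum_vn_vE_v(w_v)\ge0$. Up to a positive factor, this sum is the top self-intersection of a nef adelic line bundle \cite{Z1}.

\subsection{Inverse branches and normal forms}

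For a ball $B\subset\Pj^k$, let $\Omega_B$ be the set of sequences $\gamma=(g_n)$ of inverse branches of $f^n$ on $B$ such that $f\circ g_{n+1}=g_n$ and $\operatorname{diam}g_n(B)\to0$. Giving the weight $d^{-kn}$ to each branch of order $n$ defines a measure $P$ of mass at most $1$ on $\Omega_B$. The map $(y,\gamma)\mapsto(g_n(y))_n$ identifies $\mu|_B\otimes P$ with a restriction of the natural extension $\hat\mu$ of $\mu$. Finitely many sets $B\times\Omega_B$, with disjoint balls $B$, cover the natural extension up to an arbitrarily small measure \cite{BD}.

We fix $0<\epsilon\ll\lambda_k$ and write the points of $\C^k$ as $(w,z)$, where the number of variables $z$ is the multiplicity of $\lambda_1$. The following is contained in \cite[Theorem 1.4, Propositions 2.6 and 5.1]{BDM}.

\begin{thm}\label{nf}
For $\hat\mu$-almost every orbit $\hat x$ there is a chart $\psi_{\hat x}$ centered at $x_0$ such that $\psi_{\hat x_{-n}}\circ f^{-n}_{\hat x}=R^n\circ\psi_{\hat x}$. Here $R^n$ is a polynomial automorphism, of degree at most a constant $q$, of the form
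\[R^n(w,z)=(R'_n(w),\,L_nz+p_n(w)).\]
The coefficients of $R'_n$ are $O(e^{-n(\lambda_k-\epsilon)})$, those of $L_n$ and $p_n$ are $O(e^{-n(\lambda_1-\epsilon)})$, and $\|(dR^n)^{-1}\|=O(e^{n(\lambda_1+\epsilon)})$. In particular $R^n=L_n$ is linear when $\lambda_1=\lambda_k$.
\end{thm}

Outside a set of small measure, the charts are defined on balls of a fixed radius and are uniformly bi-Lipschitz. We call $n$ a \emph{good time} when $\hat x_{-n}$ avoids this set. For almost every $\gamma\in\Omega_B$, choose a typical $x\in B$. Pulling back from a large good time extends the chart of $(x,\gamma)$ to $B$. We call it \emph{the chart of $\gamma$}. Its $z$-directions form the Oseledets space $E_1$ of exponent $\lambda_1$.

\section{Small hypersurfaces and the Green current}

\subsection{Proof of Theorem \ref{equi}}

Let $Q$ be one of the $Q_n$. Let $D$ be its degree, $m$ its largest multiplicity, and $D'=D-m$. By Euler's identity, the divided derivatives $\partial^{(\alpha)}Q=\partial^\alpha Q/\alpha!$ of order $|\alpha|=m$ have no common zero. We set
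\[w_v=\frac1{D'}\log\max_{|\alpha|=m}|\partial^{(\alpha)}Q|_v-G_v,\qquad\Phi_v=\frac{D'}Dw_v-u_v .\]
Let us bound $\int\Phi_v\,d\mu_v$ as $n\to\infty$, so that $m/D\to0$.

At a finite place where $F$ has good reduction, $\mu_v$ is the Dirac mass at the Gauss point. Divided derivatives do not increase the Gauss norm, so $\int\Phi_v\,d\mu_v\le0$.

Let $v$ be one of the finitely many other finite places. Let $\mu_{v,j}$ be the measure associated with $d^{-j}\log\|F^j\|_v$, a function which is $O(d^{-j})$-close to $G_v$. Integration by parts gives $|\int\Phi_v\,d(\mu_v-\mu_{v,j})|\le Cd^{-j}$, uniformly in $Q$. The measure $\mu_{v,j}$ is the average over the points $x\in F^{-j}(t)$, where $t$ is the generic point of $\mathbb A^{k+1}$ with the Gauss norm. The norm of $Q$ under $F^j$ is a nonzero polynomial over $K$, so it has no zero in the open unit polydisc centered at $t$. Hence $Q$ has no zero, and thus has constant modulus, on a polydisc around $x$ whose radius does not depend on $Q$. Cauchy's inequalities give $\Phi_v(x)\le C_jm/D$. Therefore $\limsup\int\Phi_v\,d\mu_v\le0$.

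At an archimedean place, rescale $Q$ so that $\sup u_v=0$, and extract a subsequence with $u_v\to u$ in $L^1$. Euler's identity gives $\Phi_v\ge-o(1)$. For each small $r$, Cauchy's inequalities give
\[\frac{D'}Dw_v(x)\le\sup_{B(x,r)}u_v+\eta(r)+\frac mD\log\frac Cr ,\]
where $\eta(r)\to0$ is a modulus of continuity for $G$. Hence $w_v\to u$ in $L^1$, and $\int\Phi_v\,d\mu_v\to0$.

As $h(Q)\to0$, we obtain $\limsup\sum_vn_v\int w_v\,d\mu_v\le0$. By (H1) and (H2), $\int w_v\,d\mu_v-E_v(w_v)\to0$ at every place. At an archimedean place, each limit $u$ thus satisfies $E_v(u)\ge\int u\,d\mu$. So $u$ is constant, which is the assertion. \qed

\subsection{Forward images of a small hypersurface}

Let $V$ be a non-preperiodic irreducible hypersurface over $\Qb$. We have $f_*S_n=d^{k-1}S_{n+1}$. For an irreducible subvariety $W$ over $\Qb$, set $\nu(W)=\Lim\mult_WS_n$.

\begin{lem}\label{convex}
Assume that $\nu(W)=0$ whenever $\operatorname{codim}W<j$. Let $\delta>0$, and let finitely many bounded real sequences $(b_n)$ be given. There is a rational convex combination $\sum a_nS_n$ with multiplicity at most $\delta$ along every $W$ of codimension $<j$, and such that $|\sum a_nb_n-\Lim b_n|\le\delta$ for each of these sequences.
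\end{lem}

\begin{proof}
The set $\mathfrak X$ of those $W$ is countable, and compact for the constructible topology. The functions $W\mapsto\mult_WS_n\in[0,1]$ are continuous on it. If the lemma fails, a continuous linear form on $C(\mathfrak X)\times\mathbb R^r$ is larger than some $c>0$ at all the points $(\mult S_n,\,b_n-\Lim b_n)$. Since every measure on $\mathfrak X$ is atomic, applying $\Lim$ gives $0\ge c$.
\end{proof}

The following proposition is proved in subsection \ref{apmult}.

\begin{prop}\label{mult}
If $V$ contains no totally invariant subvariety, then $\nu=0$.
\end{prop}

\begin{cor}\label{ST}
If moreover $V$ is small, then $\Lim S_n=T$.
\end{cor}

\begin{proof}
All the $V_n$ are small and defined over one number field. A rational convex combination of the $S_n$ is therefore the normalized divisor of a form of height zero. By Lemma \ref{convex} with $j=k+1$, applied to the values of the $S_n$ on test forms, such combinations converge to $\Lim S_n$ with multiplicities tending to $0$. Theorem \ref{equi} applies.
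\end{proof}

\section{Straightening of the Green current}

In this section we prove Theorem \ref{rigid}, and we work under its hypotheses. The $V_n$ are distinct, so we may assume that none of them is critical.

\subsection{Lifts to the jet spaces}

Let $\JJ^l\to\Pj^k$ be the bundle of $l$-jets of smooth hypersurface germs, so that $\JJ^1=Y$. We fix a projective compactification of it over $\Pj^k$. A hypersurface $A$ has a lift $A^{(l)}$ to $\JJ^l$.

Let $R$ be a closed positive current of bidimension $(k-1,k-1)$ on $\JJ^l$ which is annihilated by the contact forms. We call $R\wedge\omega^{k-1}$ its \emph{horizontal measure}. This measure determines, monotonically, $R\wedge\beta$ for every positive form $\beta$ of bidegree $(k-1,k-1)$ on $\Pj^k$. It therefore determines the projection of $R$ and the measure $R\wedge T^{k-1}$.

\begin{lem}\label{jets}
The currents $[V_n^{(l)}]/\deg V_n$ have bounded mass. The restriction $S^l$ of their Banach limit to $\JJ^l$ projects to $T$. The measures $S^l\wedge(d^{-n}f^{n*}\omega)^{k-1}$ converge to $S^l\wedge T^{k-1}$, and all are probability measures on $\JJ^l$.
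\end{lem}

\begin{proof}
The $l$-jet of $V_n$ at $f^n(t)$ is a rational function of $t\in V$ of degree $O(d^n)$. The lift of $f^n_*[V]=d^{(k-1)n}\deg V\cdot S_n$ thus has volume $O(d^{(k-1)n})$. This is the first assertion.

Take generic affine coordinates $(x,y)\in\C^{k-1}\times\C$, and view $V_n$ as a multivalued graph over $x$. The volume bound gives, over bounded sets,
\[\int_{V_n}\frac{|\nabla_x\,\partial^Iy|^2}{(1+|\partial^Iy|^2)^2}\,d\mathrm{vol}(x)=O(\deg V_n)\]
for every multi-index $I$. By induction on $|I|$ and Chebyshev's inequality, the functions $\partial^Iy$ are tight for the measures $d\mathrm{vol}(x)/\deg V_n$. Finitely many such measures dominate $S_n\wedge\omega^{k-1}$. Hence the part of the limit carried by the boundary projects to $0$. The last assertion follows from (C2) and the uniform convergence of the potentials of $d^{-n}f^{n*}\omega$.
\end{proof}

Note that $\tilde\mu=S^1\wedge T^{k-1}$. For an inverse branch $g$ of $f^n$ on $B$, set $S^l_g=d^ng^*S^l$. This current projects to $T$, because $f^*T=dT$. Since $f_*S_n=d^{k-1}S_{n+1}$ and $\Lim$ is shift invariant, $S^l\ge d^{-kn}\sum_gS^l_g$ over $B$. So $(S^l_{g_n})_n$ is a positive supermartingale. For almost every $\gamma\in\Omega_B$ it converges to a closed positive current $S^l_\gamma$, and
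\begin{equation}\label{super}
S^l\ge\int S^l_\gamma\,dP(\gamma).
\end{equation}
The mean horizontal mass of $S^l_{g_n}$ outside a compact set is at most that of $S^l$. By Fatou's lemma no horizontal mass escapes to infinity, and $S^l_\gamma$ projects to $T$.

These limits are equivariant under $f$. In particular, the measures $S^1_\gamma\wedge T^{k-1}$ define an invariant measure on the projective cotangent bundle over the natural extension.

\subsection{Polynomial leaves}

Let $N_\gamma\subset Y|_B$ be the set of covectors which annihilate the $z$-directions of the chart of $\gamma$. Let $D_\gamma\le T$ be the projection of $1_{N_\gamma}S^1_\gamma$. This closed current depends only on $w$. Thus $D_\gamma^k=0$, and $D_\gamma=0$ if $\lambda_1=\lambda_k$.

\begin{prop}\label{leaves}
For almost every $\gamma$, $T=D_\gamma+\int[A]\,dm_\gamma(A)$ on $B$. In the chart of $\gamma$, each $A$ is a component of a hypersurface $\theta\cdot z+p(w)=0$, where $\theta\ne0$ and $p$ is a polynomial of bounded degree. Outside $N_\gamma$, the currents $S^1_\gamma$ and $\int[A^{(1)}]\,dm_\gamma$ have the same horizontal measure.
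\end{prop}

\begin{proof}
Fix $l$ with $l(\lambda_k-\epsilon)>q(\lambda_1+2\epsilon)$. Let $\JJ'\subset\JJ^l|_B$ be the open set of jets whose conormal is not in $N_\gamma$. Let $\Sigma\subset\JJ'$ be the closed submanifold formed by the jets of the hypersurfaces $\theta\cdot z+p(w)=0$ with $\deg p<l$.

Let $n$ be a good time. Consider a jet over $g_n(y)$ which lies in a fixed compact set $\mathcal K\subset\JJ^l$. In the chart at time $-n$, it is the jet of $\{H=0\}$, where $H$ is a polynomial with bounded coefficients and $|dH|=1$ at the base point. Its image under $f^n$ is the jet of $\{H\circ R^n=0\}$. By Theorem \ref{nf}, at the point $y$:
\begin{itemize}
\item the gradient of $H\circ R^n$ has norm at least $c\,e^{-n(\lambda_1+\epsilon)}$;
\item its derivatives of order $\ge2$ involving $z$ are $O(e^{-n(\lambda_1+\lambda_k-2\epsilon)})$;
\item its derivatives of order $l$ are $O(e^{-n(\lambda_k-\epsilon)l/q})$.
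\end{itemize}
The last two quantities are negligible compared with the first. So if the image jet lies in a fixed compact subset of $\JJ'$, its distance to $\Sigma$ is $o(1)$.

Let $b_n(\gamma)$ be the horizontal mass of the part of $S^l_{g_n}$ which comes from jets outside $\mathcal K$. Then
\[\int b_n\,dP\le\big(S^l\wedge(d^{-n}f^{n*}\omega)^{k-1}\big)(\JJ^l\setminus\mathcal K).\]
By Lemma \ref{jets}, this is less than a given $\delta$ for large $n$, if $\mathcal K$ is large. We may also arrange that each $n$ is good outside a set of measure $\delta$. Outside a set of measure $O(\sqrt\delta)$, there are then infinitely many good times with $b_n\le\sqrt\delta$. Letting $\delta\to0$, we find that $S^l_\gamma$ has no horizontal mass in $\JJ'\setminus\Sigma$.

On $\Sigma$, the contact forms define the foliation whose leaves are the lifts of the hypersurfaces $A$. The closed positive current $1_\Sigma S^l_\gamma$ is directed by this foliation, so it is an integral of its leaves.
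\end{proof}

\subsection{Equality of the exponents}

\begin{prop}\label{equal}
We have $\lambda_1=\lambda_k$.
\end{prop}

\begin{proof}
Assume that $\lambda_1>\lambda_k$. We first show that $D_\gamma\wedge T^{k-1}=0$ almost surely. Otherwise there are a ball $B$ and a cut-off function $0\le\chi\le1$ on $B$ such that $R_0=\int D_\gamma\,dP$ satisfies $c:=\int\chi R_0\wedge T^{k-1}>0$. The currents $R_m=d^{-(k-1)m}f^m_*(\chi R_0)$ are dominated by $T$, and their masses tend to $c$. By the Cauchy--Schwarz inequality, $dR_m=O(d^{-m/2})$. A limit value $R\le T$ is thus closed and of mass $c$. By B\'ezout's theorem,
\[R^k=\rho\mu\quad\text{with}\quad0\le\rho\le1,\quad\int\rho\,d\mu=c^k .\]

Let $g$ be a branch of order $n$ on a ball $B'$, and let $[g]=\{\gamma\in\Omega_{B'}:g_n=g\}$. The current $d^ng^*R_m$ is an average of $d^{km}$ terms, indexed by the preimages of order $m$ of $g(y)$, and each term is at most $T$. Consider a term given by a branch $g'$ of order $n+m$ with small image. It vanishes unless $g'(B')\subset B$. In that case it is at most $d^{k(n+m)}\int_{[g']}D_\gamma\,dP$, by equivariance. Letting $m\to\infty$, we get
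\[d^ng^*R\le d^{kn}\int_{[g]}D_\gamma\,dP+\big(1-d^{kn}P([g])\big)\,T .\]
Take $g=g_n$. For almost every $\gamma$, the right-hand side tends to $D_\gamma$, by the martingale theorem. By (C1), $(\rho\circ g_n)\mu=(d^ng_n^*R)^k$ tends to $D_\gamma^k=0$. The sets $B'\times\Omega_{B'}$ almost cover the natural extension and $\hat\mu$ is invariant, so $\int\rho\,d\mu=0$. This is a contradiction.

It follows that $\mu=(\int[A]\,dm_\gamma)^k$, and that $S^1_\gamma\wedge T^{k-1}$ is carried by covectors which do not annihilate $E_1$. An invariant measure on the projective cotangent bundle is carried by the dual Oseledets spaces. These covectors therefore annihilate the sum of the other Oseledets spaces, which is nonzero. So the conormals of $k$ leaves are linearly dependent at almost every intersection point. This contradicts Lemma \ref{transv}.
\end{proof}

\subsection{An algebraic family of subspaces}

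From now on the branches are linear in the charts, and the leaves $A$ are affine hyperplanes. We lift $\mu=\int[A_1\cap\dots\cap A_k]\,dm_\gamma^{\otimes k}$ by recording the $k$ conormals. This gives an invariant measure on the bundle $\Pj(T^*)^k$ over the natural extension.

We use the following theorem of Ledrappier \cite{L}. Consider a log-integrable linear cocycle which is measurable with respect to a decreasing generating $\sigma$-algebra, and whose exponents are all equal. Then the conditional measures of any invariant measure on its projective bundle are measurable with respect to that $\sigma$-algebra. We apply it to $(T^*)^{\otimes k}$, through the Segre embedding.

The conditional measures $\Theta_y$ on $\Pj(T^*_y)^k$ thus depend only on the point $y$, and not on its past. They are invariant under $df$. So is their marginal $\nu_y$, which is the conditional measure of $S^1_\gamma\wedge T^{k-1}$. By Lemma \ref{transv}, $\nu_y$ is not carried by a hyperplane.

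We write $\nu_y=\sum_{s=1}^k\nu_y^{(s)}$. Here $\nu^{(s)}_y$ is carried by countably many $s$-dimensional subspaces of $T_y^*$ and charges no smaller subspace. Subspaces are identified with their projectivizations.

The following observation will be used repeatedly. Fix a measurable function on $J$. For almost every $(x,y,\gamma)$, there are infinitely many good times at which both $g_n(x)$ and $g_n(y)$ lie in one compact set where this function is continuous. Indeed, if $\mu(\mathcal K)>1-\delta$, each of the events $g_n(x)\notin\mathcal K$ and $g_n(y)\notin\mathcal K$ has measure at most $\delta$, and Lusin's theorem applies. We call these \emph{Lusin times}.

\begin{prop}\label{family}
There are an integer $s\geq1$ and an irreducible variety $Z$ of $s$-dimensional subspaces of $T^*\Pj^k$, generically finite over $\Pj^k$ and invariant under an iterate of $f$, with the following properties. For almost every $y$, each point $U\in Z$ over $y$ satisfies $\nu_y^{(s)}(U)>0$, and these subspaces span $T^*_y$. The sheets of $Z$ are constant in the charts.
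\end{prop}

\begin{proof}
We read covectors in the charts. Along a subsequence of Lusin times, $\nu_{g_n(x)}$ and $\nu_{g_n(y)}$ have a common limit $\nu_\infty$, which is not carried by a hyperplane. The transposed maps ${}^tL_n/\|L_n\|$ send these measures to $\nu_x$ and $\nu_y$, and we may assume that they converge to some $M\ne0$. Then $\nu_x$ and $\nu_y$ both dominate the nonzero measure $M_*(1_{(\ker M)^c}\nu_\infty)$. So, for some $s$, the measures $\nu_x^{(s)}$ and $\nu_y^{(s)}$ charge a common $s$-dimensional subspace.

Fix $x$ and $\gamma$. Only countably many subspaces arise from $\nu_x$. Hence there are a holomorphic field $\sigma$ of subspaces on $B$ and $c>0$ such that $\nu_y^{(s)}(\sigma(y))\ge c$ on a set of positive measure.

Let $B'$ be a ball with $\mu(B')P(\Omega_{B'})>0$. By mixing, there are $c'>0$ and $B_0\Subset B$ with the following property. For large $n$, at least $c'd^{kn}$ branches $g:B'\to B_0$ of order $n$ satisfy $\nu_y^{(s)}(g^*\sigma(y))\ge c$ on a set of measure at least $c'$. Only finitely many holomorphic fields on $B'$ have this property, because two distinct fields differ almost everywhere. One of them, $\sigma'$, is thus equal to $g^*\sigma$ for a fixed proportion of the branches, for infinitely many $n$. By Lemma \ref{alg} of the appendix, the Zariski closure $Z$ of its graph has dimension $k$.

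The finite measure $\int\sum_U\nu_y^{(s)}(U)\,\delta_U\,d\mu(y)$ is invariant and charges $Z$. By Poincar\'e recurrence, $Z$ is periodic, and we replace $f$ by an iterate fixing it. Let $X$ be the normalization of $\Pj^k$ in the function field of $Z$. Then $f$ lifts to a finite polarized endomorphism $f'$ of $X$. The normalized pull-back of $\mu$ is the equilibrium measure of $f'$, which is ergodic \cite{DS3}. So all the sheets are charged.

At a Lusin time, a sheet varies by $O(e^{-n(\lambda_1-\epsilon)})$ on $g_n(B)$, whereas $\|L_n\|\|L_n^{-1}\|=O(e^{2n\epsilon})$. The sheets are therefore constant in the charts.

Finally, restrict $S^1$ to the algebraic set of covectors which belong to a member of $Z$. By (C2) and (\ref{super}), its projection is a nonzero closed current $R\le T$ on $\Pj^k$. So $0\ne R^k\le\mu$. If the sheets did not span, $R$ would depend on fewer than $k$ variables in the charts, and $R^k$ would vanish.
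\end{proof}

\subsection{Proof of Theorem \ref{rigid}}\label{end}

We call $f$ \emph{flat} if there are $c>0$ and, for $\mu$-almost every $y$, a germ $\mathfrak h_y$ of flat hermitian metric at $y$, with two properties. First, $f^*\mathfrak h_{f(y)}=c\,\mathfrak h_y$. Second, on some ball meeting $J$, almost all the $\mathfrak h_y$ are germs of a single metric. The next proposition is proved in subsection \ref{apflat}.

\begin{prop}\label{flat}
If $f$ is flat, then assertion (a) of Theorem \ref{rigid} holds.
\end{prop}

\noindent\textbf{The case $s=1$.} The sheets define an $f'$-invariant foliation on $X$, and $\tilde\mu(Z)>0$ by (\ref{super}). If this foliation has a rational first integral, we are in case (b). Assume that it has none. By Jouanolou's theorem \cite{Gh}, it has finitely many invariant prime divisors. Their sum $\Delta_0$ has a totally invariant support.

Let $\eta$ be a rational $1$-form defining the foliation. Write $f'^*\eta=a\eta$ and $\Delta=\operatorname{div}\eta+\Delta_0$. Near a generic point of a prime divisor, $f'$ has the form $(x_1^e,x_2,\dots,x_k)$. The pull-back of a local generator of the foliation vanishes there to order $e-1$ if the divisor is invariant, and to order $0$ otherwise. Hence $\operatorname{div}a=f'^*\Delta-\Delta$.

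Write $f'^{n*}\eta=a_n\eta$, and let $\phi_n=d^{-kn}\log|\mathrm{Norm}_{f'^n}a_n|$. On the regular part of $X$,
\[dd^c\phi_n=[\Delta]-d^{-kn}f'^n_*[\Delta],\]
and the last term has mass $O(d^{-n})$. The norms have degree $O(d^{kn})$, so the $\phi_n$ are relatively compact in $L^1$ modulo constants. A limit value $\phi$ satisfies $dd^c\phi=[\Delta]$. The function $\phi\circ f'-\phi-\log|a|$ is pluriharmonic outside a set of codimension $2$, hence constant. So $f'$ multiplies $e^{-\phi}|\eta|$ by a constant.

In a chart, each sheet of $e^{-\phi}|\eta|$ reads $b(z)|\theta\cdot dz|$, with $\theta$ constant and $b$ continuous and positive. The ratio $b(x)/b(y)$ equals the corresponding ratio at $g_n(x)$ and $g_n(y)$. The latter tends to $1$ along Lusin times, so $b$ is constant. Since the sheets span, the sum of $e^{-2\phi}|\eta|^2$ over the sheets is a flat hermitian metric. Thus $f$ is flat.

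\medskip\noindent\textbf{The case $s\ge2$.} We work in the chart of $\gamma$, shrink $B$ to a Euclidean ball, and fix a sheet $U$. Grouping the hyperplanes by direction, we write $T=\int S_\theta\,d\eta(\theta)$. Here $S_\theta$ is the pull-back of a measure $m_\theta$ on $\C$ by the linear form $\theta$.

Along Lusin times, the restrictions of ${}^tL_n$ to the sheet are bounded modulo scalars. Otherwise, as in the proof of Proposition \ref{family}, $\nu_x^{(s)}$ would charge a proper subspace of $U$. Passing to the limit, we see that $\nu_y|_U$ does not depend on $y$. Neither does the restriction to $U^s$ of the $s$-fold marginal of $\Theta_y$. This means that, for almost all $\theta,\theta_1,\dots,\theta_s\in U$, the measures
\[S_\theta\wedge T^{k-1}\qquad\text{and}\qquad S_{\theta_1}\wedge\dots\wedge S_{\theta_s}\wedge T^{k-s}\]
are constant multiples of $\mu$.

Choose $\theta_0,\dots,\theta_s$ generic for $\nu_y^{(s)}|_U$. Any $s$ of them form a basis of $U$. Each $S_{\theta_i}\wedge T^{k-1}$ is a nonzero multiple of $\mu$, so $\supp S_{\theta_i}\supset J\cap B$. Let $\mathrm{pr}:B\to U^*\simeq\C^s$ be the projection. The product of any $s$ of the $S_{\theta_i}$ is the pull-back by $\mathrm{pr}$ of the product of the corresponding $m_{\theta_i}$. By Lemma \ref{pos}, its wedge product with $T^{k-s}$ is nonzero. After normalization, each of these product measures thus solves
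\begin{equation}\label{kappa}
\mathrm{pr}^*\kappa\wedge T^{k-s}=\mu .
\end{equation}
For almost every $y$, the measure $T^{k-s}$ is nonzero on the fiber of $\mathrm{pr}$ through $y$, hence on the nearby fibers. So (\ref{kappa}) determines $\kappa$ near $\mathrm{pr}(y)$, and all the product measures are proportional there.

Take $y$ as the origin and write $\theta_0=\sum_{i\geq1}c_i\theta_i$, where all $c_i\ne0$. Let $\Sigma_i\ni0$ be the germ of $\supp m_{\theta_i}$. Compare the products associated with $(\theta_1,\theta_2,\dots,\theta_s)$ and $(\theta_0,\theta_2,\dots,\theta_s)$. For all small $t_i\in\Sigma_i$, the measure $m_{\theta_1}$ is a fixed multiple of the image of $m_{\theta_0}$ under
\[t\mapsto\Big(t-\sum_{i\ge2}c_it_i\Big)/c_1 .\]
So $m_{\theta_1}$ is locally invariant under the translations by $(c_2/c_1)\Sigma_2$. Symmetrically, $m_{\theta_2}$ is locally invariant under $(c_1/c_2)\Sigma_1$, whence $\Sigma_1\subset(c_2/c_1)\Sigma_2$. Thus $m_{\theta_1}$ is locally invariant under the translations by its own support. It has no atom, so it is locally a Lebesgue measure on a real line or on $\C$. The same holds for each $m_{\theta_i}$. Therefore $\kappa$ is, near $\mathrm{pr}(y)$, a Lebesgue measure on a real subspace $E$ which spans $\C^s$. By ergodicity of $f'$, $\dim E$ is almost everywhere constant.

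The measure $\nu_y^{(s)}|_U$ charges no proper subspace. Its barycenter is thus a canonical hermitian form on $\C^s$, defined up to a factor. We fix the factor by requiring that the induced volume on $E$ be $\kappa$.

The resulting germ of transverse metric does not depend on $\gamma$. Indeed $\nu_y$ and $\kappa$ do not. So the transverse change of coordinates between two charts has a unitary differential at $\kappa$-almost every point. It restricts to an isometry between open sets of real subspaces, and is therefore affine and unitary.

By (\ref{kappa}), $f$ multiplies $\kappa$ by $d^s$, so it multiplies this metric by $d^{2s/\dim E}$. Summing over the sheets, which span, we find that $f$ is flat. \qed

\section{Application to small hypersurfaces}

We now prove Theorem \ref{main}. Assume that $V$ is small and not preperiodic. By Corollary \ref{ST}, Theorem \ref{rigid} applies. We rule out its two cases. Let $h$ denote a Weil height.

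\medskip\noindent\textbf{Case (a).} The data are defined over $\Qb$. In the toric case this is because $\psi$ sends torsion points to preperiodic points. In the abelian case, $\psi$ is a finite cover branched along postcritical hypersurfaces (see subsection \ref{apflat}).

The complement of $\psi(\mathbb G)$ is algebraic and backward invariant, so its components are totally invariant. It does not contain $V$. Since $\psi$ has finite fibers, $h(x)\le C\hat h(\psi(x))+C$ on $\mathbb G$. Applying this along the orbits of $\varphi$, we see that the canonical height of $\mathbb G$ is at most $C\,\hat h\circ\psi$. So some component of $\psi^{-1}(V)$ has Zariski dense points of arbitrarily small height. By the Bogomolov conjecture for tori and abelian varieties \cite{Z2,Z3}, it is a torsion translate of an algebraic subgroup. As $\varphi$ has scalar differential, this translate is preperiodic. Hence so is $V$, a contradiction.

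\medskip\noindent\textbf{Case (b).} Let $X$ be the normalization of $\Pj^k$ in the function field of $Z$, and $f'$ the lift of $f^N$. Let $\pi:X\dashrightarrow C$ be a first integral with irreducible general fiber. Then $\pi\circ f'=f_C\circ\pi$ for an endomorphism $f_C$ of the curve $C$. Comparing the degrees of the fibers gives $\deg f_C=d^N$.

Periodic fibers project to periodic hypersurfaces. These have Zariski dense periodic points \cite{F1}, so they are defined over $\Qb$. Since $Z$ is the Zariski closure of their conormal lifts, $X$, $\pi$ and $f_C$ are defined over $\Qb$.

As $f'$ is finite and open, the domain of $\pi$ is forward invariant. On this domain $h(\pi(x))\le Ch(x)+C$, hence $\hat h_{f_C}\circ\pi\le C\hat h$. Let $X'$ be the normalization of the graph of $\pi$. Let $H$ and $L$ be the pull-backs to $X'$ of $\mathcal O(1)$ and of a polarization of $f_C$. For positive integers $a$ and $b$, the bundle $aH+bL$ polarizes the lift of $f'$. Its Green current is $aT+bT_C$, where $T_C$ comes from $C$. In particular $T_C$ has continuous potentials and $T_C^2=0$.

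Let $V'\subset X'$ be a component over $V_r$, dominating it. It is small for all these polarizations. By Yuan's theorem \cite{Y}, the Galois orbits of a generic sequence of small points equidistribute towards each of the normalized measures $(aT+bT_C)^{k-1}\wedge[V']$. So these measures coincide, and
\[T_C\wedge T^{k-2}\wedge[V']=c\;T^{k-1}\wedge[V']\]
for some $c\ge0$. If $c=0$, then $V'$ lies in the fiber of a point of height zero for $f_C$. This point is preperiodic, and so is $V$. Hence $c>0$.

We push these identities forward by $f'$, starting from $N$ consecutive large values of $r$. Let $B$ be a ball which avoids the branch locus and the images of the indeterminacy and critical loci of $\pi$. Choose a sheet of $X$ over $B$. With a constant $c>0$ independent of $n$, we obtain
\[T_C\wedge T^{k-2}\wedge S_n\ge c\;T^{k-1}\wedge S_n\quad\text{on }B\]
for all large $n$. Lifting to $Y$ and taking the Banach limit gives $T_C\wedge T^{k-2}\wedge S^1\ge c\,\tilde\mu$ over $B$.

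Let $\Sigma\subset Z$ be the chosen sheet. The current $1_\Sigma S^1$ is directed by the fibers of $\pi$, so $T_C\wedge1_\Sigma S^1=0$. By (C2), $\tilde\mu(\Sigma)=0$. Since $\mu$ charges no analytic set, we get $\tilde\mu(Z)=0$, a contradiction. \qed

\section{Appendix: multiplicities, algebraicity and flat maps}

\subsection{Proof of Proposition \ref{mult}}\label{apmult}

Assume that $\nu(W)>0$, with $j=\operatorname{codim}W$ minimal. We have $j\geq2$, because the $V_n$ are distinct. Let $W'$ be a component of $f^{-l}(W)$. Let $\delta$ be the degree of $f^l:W'\to W$, and $I=\mathfrak m_W\mathcal O_{W'}$. We set $p_l(W')=\delta\,e(I)/d^{kl}$. These numbers have sum $1$, and $d^{(k-j)l}\deg W'=\delta\deg W$.

We use three facts on multiplicities \cite{RS,SH}. There are finitely many divisorial valuations $v$ and integers $d_v>0$, depending on $I$, such that $e(I\mathcal O_{W'}/(Q))=\sum d_vv(Q)$ for every $Q\neq0$. For an ideal $\mathfrak a$ of finite colength, the mixed multiplicity $e(\mathfrak a,I^{[j-1]})$ equals $\sum d_vv(\mathfrak a)$. It is at most $e(\mathfrak a)^{1/j}e(I)^{1-1/j}$.

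Set $\nu(v)=\Lim v(S_n)$. The projection formula and the shift invariance of $\Lim$ give
\[d^{(k-1)l}\,\nu(W)=\sum_{W'}\delta\sum_vd_v\,\nu(v).\]
By Lemma \ref{convex}, there are forms $Q_i$ of degrees $D_i$ and integers $m_i=o(D_i)$ with two properties. First, $v(Q_i)/D_i\to\nu(v)$ for the countably many valuations $v$ above. Second, $Q_i$ has multiplicity at most $m_i$ in codimension $<j$.

The derivatives of order $m_i$ of $Q_i$ generate an ideal $\mathfrak a_i$ whose zero set has codimension at least $j$. We have $v(\mathfrak a_i)\ge v(Q_i)-C_vm_i$. After extraction, $D_i^{-j}e_{W'}(\mathfrak a_i)\deg W'$ converges to some $b(W')$, for every $W'$ in the backward orbit of $W$. B\'ezout's theorem gives $\sum b(W')\le1$, the sum being over this whole orbit. Combining these relations, we obtain for every $l$
\[\nu(W)(\deg W)^{1/j}\le\sum_{W'\subset f^{-l}(W)}b(W')^{1/j}\,p_l(W')^{1-1/j}.\]
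By H\"older's inequality, the terms outside a large finite set have a small sum, uniformly in $l$. So some fixed $W'$ satisfies $p_l(W')\ge c>0$ for infinitely many $l$.

Then $W$ is periodic. The number $p_l(W')$ is the product of the numbers $p_1\le1$ along the orbit of $W'$, so $p_1=1$ along the cycle. This cycle is therefore totally invariant. As some $V_n$ contains $W$, the hypersurface $V$ contains the irreducible variety $f^{-n}(W)$, contrary to the assumption. \qed

\subsection{An algebraicity criterion}

\begin{lem}\label{alg}
Let $\sigma$ and $\sigma'$ be holomorphic fields of $s$-dimensional subspaces of $T^*\Pj^k$ on balls $B$ and $B'$. Let $B_0\Subset B$ and $c>0$. Assume that, for infinitely many $n$, at least $cd^{kn}$ inverse branches $g:B'\to B_0$ of $f^n$ satisfy $g^*\sigma=\sigma'$. Then $\sigma'$ is algebraic.
\end{lem}

\begin{proof}
We view $\sigma(y)$ as a projective subspace through $y$, with Pl\"ucker vector $\xi(y)$. Its image under $df^n$ has Pl\"ucker vector $(\bigwedge dF^n)\xi(y)$. This defines a meromorphic map $q_n$ from $B$ to a Grassmannian $\mathrm{Gr}$, with Pl\"ucker form $\omega_{\rm Gr}$. The psh function $\log\|(\bigwedge dF^n)\xi\|$ lies between $\log|\det dF^n|-Cd^n$ and $Cd^n$. It is thus $O(d^n)$ in $L^1_{loc}$. Let $\chi$ be a cut-off function on $B$, equal to $1$ on $B_0$. The Chern--Levine--Nirenberg inequality gives
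\[\int\chi\,q_n^*\omega_{\rm Gr}\wedge(f^{n*}\omega)^{k-1}=O(d^{kn}).\]

For a line $\ell$, consider the currents $d^{-kn}(f^n,q_n)_*(\chi[f^{-n}\ell])$ on $\ell\times\mathrm{Gr}$. By Crofton's formula and Fatou's lemma, for almost every $\ell$ they have bounded mass along a subsequence of the given integers $n$. Since $f^{-n}\ell$ has area $d^{(k-1)n}$, their boundaries tend to $0$ by the Cauchy--Schwarz inequality. A limit value is a closed positive current which dominates $c$ times the graph of $\sigma'$ over $\ell\cap B'$. By Siu's theorem, this graph lies in an algebraic curve.

So there is a point of $B'$ such that the coordinates of $\sigma'$ are algebraic, of bounded degree, on a set of positive measure of lines through it. Their homogeneous Taylor components at that point are polynomials in the direction of the line. The algebraic relations can therefore be solved by Cramer's rule with polynomial coefficients, and $\sigma'$ is algebraic.
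\end{proof}

\subsection{Proof of Proposition \ref{flat}}\label{apflat}

Choose a repelling periodic point $p\in J$ in the ball where the metric is defined. We may assume that it is fixed. In flat coordinates at $p$, the map $f$ is a linear similarity $A$, of ratio $a>1$. These coordinates extend to a holomorphic map $\Psi:\C^k\to\Pj^k$, with discrete fibers, such that $f\circ\Psi=\Psi\circ A$. Its critical values are postcritical.

Let $M=\Psi^*\mu$, so that $A^*M=d^kM$. Let $\Gamma$ be the discrete group of affine unitary maps which preserve $\Psi$. We have $A\Gamma A^{-1}\subset\Gamma$. At $M$-almost every point, $\Psi^*\mathfrak h$ is the standard metric. Hence $\Gamma$ is transitive on $\mu$-almost every fiber of $\Psi$.

\medskip\noindent\emph{A lattice.} By Bieberbach's theorems \cite{W}, $\Gamma$ acts cocompactly on some real affine subspace $E_0$, of dimension $r$ say. Its orbits have $O(R^r)$ points in the ball of radius $R$, and this ball has $M$-measure at least $cR^r$. By ergodicity, there is a compact set $\mathcal K$ with $\mu(\Psi(\mathcal K))>1-\delta$. So all but a proportion $O(\delta)$ of the mass of a large ball lies in $\Gamma\mathcal K$, hence at bounded distance from $E_0$.

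Rescaling by $A^{-n}$, we see that the real linear span $E$ of $\supp M$ has dimension at most $r$. The group $\Gamma$ preserves $E$, so it acts cocompactly on it. Moreover $E$ spans $\C^k$, because $\mu$ charges no hypersurface. The translations in $\Gamma$ thus form a lattice $\Lambda$ of $E$, of finite index in $\Gamma$, and $A\Lambda\subset\Lambda$. Both $M$ and $\Psi^*T$ are invariant under every $A^{-n}\Lambda$, hence under $E$. So $M$ is a Lebesgue measure on $E$, and $a^{\dim E}=d^k$.

\medskip\noindent\emph{The abelian case.} Assume that $E\cap iE\ne0$. On this complex subspace, $\Psi^*T$ is a constant form. It is nonzero, since otherwise $\Psi$ would have a bounded lift to $\C^{k+1}$ there and would be constant. From $A^*\Psi^*T=d\,\Psi^*T$ we get $a^2=d$, hence $E=\C^k$.

Then $\mathbb G=\C^k/\Lambda$ is an abelian variety, and $\Pj^k$ is its quotient by $\Gamma/\Lambda$. Since $h^{1,1}(\Pj^k)=1$, the linear part of $\Gamma$ preserves a single hermitian form up to a factor, so it is irreducible. The map $A$ normalizes this finite group. By Schur's lemma, a power of $A$ is scalar.

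\medskip\noindent\emph{The toric case.} Otherwise $E$ is totally real, $a=d$, and $\Psi$ induces a holomorphic map $\psi$ on $\mathbb G=\C^k/\Lambda\simeq(\C^*)^k$. The map $A$ induces a monomial map $\varphi$.

By rescaling, $\Psi^*T$ has mass $O(R)$ on every affine disc contained in the ball of radius $R$. By periodicity, $\psi^*T$ has finite mass on every curve along which only one coordinate of $\mathbb G$ varies. So does $\psi^*\omega$, because $\omega-T$ has a bounded potential. Hence $\psi$ is separately rational, and therefore rational.

Write $\psi=[\psi_0:\dots:\psi_k]$ with Laurent polynomials having no common zero. Let $\mathcal P$ be the convex hull of their exponents, which has nonempty interior. Since $F$ has no base point, the polytope of $F(\psi_0,\dots,\psi_k)$ is $d\,\mathcal P$. The relation $f\circ\psi=\psi\circ\varphi$ shows that ${}^tA/d$ maps $\mathcal P$ onto a translate of itself. So $A/d$ has finite order, and an iterate $\varphi^N$ is the $d^N$-th power map. \qed

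\end{document}
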